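\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[scale=0.74]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\db}{\bar\partial}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title{On the depth of local complete intersections in projective space}
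\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a local complete intersection of codimension $c\geq2$ in complex projective space is a complete intersection if its first $3\binom c2+1$ deficiency modules vanish. The scheme may be singular or non-reduced, and nothing is assumed about its degree or dimension. Equivalently, if a homogeneous ideal $I$ of height $c$ in a polynomial ring $S$ is not a complete intersection, then it needs more than $c$ generators at some prime of height at most $\pd(S/I)+3\binom c2+1$.
\end{abstract}

\maketitle

\section{Introduction}

Degeneracy loci are the main source of subvarieties of small codimension which are not complete intersections. All the known constructions become singular when the dimension is large compared with the codimension.

The loci of twisted differential forms, whose Hilbert schemes were described by Tanturri \cite{Ta}, are a typical case. They include the projected Veronese surface and the Palatini scroll. A general one, of codimension $c$, fails to be a local complete intersection along a subset of codimension $2c+2$ of the ambient space. Likewise, Cohen--Macaulay ideals of height two and Gorenstein ideals of height three which are not complete intersections fail to be so already in codimension at most $6$ and $10$. This follows from the structure theorems of Hilbert--Burch and of Buchsbaum--Eisenbud \cite{BE}. Huneke and Ulrich \cite{HU} found bounds of this kind in the linkage class of a complete intersection.

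One would like to know whether such bounds exist when no structure theorem is available. Hartshorne \cite{Ha} conjectured that a smooth subvariety of codimension $c$ and dimension greater than $2c$ is always a complete intersection. Most positive results bound the degree \cite{Ha,ESS,Fe}, the degrees of the equations \cite{BEL}, or their number \cite{Fa}.

In codimension two there is a criterion of another nature. By the syzygy theorem of Evans and Griffith \cite{EG}, a bundle of rank $r$ on $\pp^N$ splits if its first $r-1$ intermediate cohomology modules vanish; see also \cite{Ein}. Via the Serre construction, a projectively normal smooth subvariety of codimension two and dimension at least four is then a complete intersection. Recent results in this direction can be found in \cite{KS}. In higher codimension no bundle of small rank is attached to the subvariety, and this argument does not apply.

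Our main result is a criterion of this type in every codimension. We write $\Hh^i_*(\cI_X)=\bigoplus_m\Hh^i(\pp^N,\cI_X(m))$ for the deficiency modules of $X$.

\begin{thm*}
Let $c\geq 2$ and let $S$ be a polynomial ring over $\CC$.
\begin{enumerate}[label=\textup{\roman*.}]
\item Let $X\subset\pp^N$ be a closed subscheme which is a local complete intersection of pure codimension $c$. If
\[
\Hh^i_*(\cI_X)=0\qquad\text{for }1\leq i\leq 3\tbinom c2+1,
\]
then $X$ is a complete intersection.
\item Let $I\subset S$ be any ideal of height $c$, homogeneous for some positive degrees of the variables. If $I$ is not a complete intersection, then there is a prime $\mathfrak p$ such that $I_{\mathfrak p}$ needs more than $c$ generators and
\[
\operatorname{ht}\mathfrak p\leq\pd(S/I)+3\tbinom c2+1 .
\]
\end{enumerate}
\end{thm*}

Part i.\ is Theorem \ref{main} and part ii.\ is Theorem \ref{height}. A consequence for Hilbert schemes is drawn in Corollary \ref{hilb}.

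For $c=2$ the bounds are sharp, as the Segre threefold in $\pp^5$ shows. In part ii.\ the ideal need not be radical, unmixed or Cohen--Macaulay, and the projective dimension appears with coefficient one. This is why part i.\ involves a number of modules depending on $c$ alone.

The main tool is the fact that the Atiyah class \cite{At} of a line bundle $\cL$ annihilates the groups $\Hh^q(\Omega^p\otimes\cL)$. We apply it to two descriptions of the derived self-intersection of $X$. One comes from the free resolution of the ideal, the other from the exterior algebra of the conormal bundle. On a flag bundle both are filtered by sums of line bundles, and comparing them relates the degrees of the equations to the Chern roots of the normal bundle.

The second description is a form of the homotopy Lie structure on the shifted normal bundle, which goes back to Kapranov \cite{Ka} and was developed in \cite{AC,CCT,Yu}; we prove the statement we need. The idea of bounding the zero locus of a minimal generator is due to Evans and Griffith. Chern roots, flag bundles and a construction of the equations one at a time also occur in Fedorov's work on varieties of small degree \cite{Fe}, where they are combined with Mori theory.

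\medskip
The paper is organized as follows. In Sect.~\ref{prelim} we introduce the Chern roots and a cohomology theory on the flag bundle. In Sect.~\ref{self} we construct the filtration of the self-intersection. In Sect.~\ref{bound} we bound the degree of the next equation to be chosen, and in Sect.~\ref{trans} we prove that this equation is transversal to the previous ones. Sect.~\ref{appl} deals with arbitrary ideals and with Hilbert schemes.

\medskip
Hartshorne's conjecture itself is not proved here: we cannot remove the vanishing hypothesis, and for $c\geq3$ we do not expect our bound to be sharp.

\section{Preliminary constructions and first properties}\label{prelim}

\subsection{Notation and Chern roots}
Let $S$ be the homogeneous coordinate ring of $\pp^N$. Let $X\subset\pp^N$ be a local complete intersection of pure codimension $c\geq2$ and dimension $n=N-c$. We denote by $I$ its saturated ideal and by $\cC=\cI_X/\cI_X^2$ its conormal bundle, and we set
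\[
t=3\tbinom c2+2,\qquad J=t-2c,\qquad p=\pd(S/I).
\]
Until the end of Sect.~\ref{trans} we assume that
\[
\depth S/I\geq t .
\]
This is equivalent to the hypothesis of part i.\ of the Theorem. It implies $n\geq t-1\geq 3c-2$ and, by the Auslander--Buchsbaum formula,
\begin{equation}\label{budget}
p+J+c-1\leq n .
\end{equation}

Pull-backs are omitted from the notation. The hyperplane class is $h$, and $\omega$ is the Fubini--Study form representing it. We order $\CC$ lexicographically, first by real and then by imaginary part. This total order is compatible with addition and extends the order of $\mathbb R$.

\begin{lem}\label{roots}
There are non-zero complex numbers $x_1,\dots,x_c$ such that $c(\cC^*)=\prod_i(1+x_ih)$ in $\Hh^*(Z,\CC)$, for every morphism $Z\to X$ with $Z$ smooth and projective.
\end{lem}

\begin{proof}
Barth's theorem holds for local complete intersections: the map $\Hh^j(\pp^N,\CC)\to\Hh^j(X,\CC)$ is bijective for $j\leq n-c$ (\cite{Og}; see also \cite[\S9]{FL}). Since $n-c\geq2(c-1)$, we have $c_i(\cC^*)=\gamma_ih^i$ on $X$ for $i<c$, with $\gamma_i\in\CC$. By the self-intersection formula, $c_c(\cC^*)=\gamma_ch^c$ on $Z$, where $\gamma_c=\deg X\neq0$. It remains to factor the polynomial $\sum\gamma_iT^i$.
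\end{proof}

We say that forms $f_1,\dots,f_r\in I$, of degrees $a_1,\dots,a_r$, are \emph{transversal} if the induced map
\[
\cD:=\bigoplus_{j=1}^r\cO_X(-a_j)\longrightarrow\cC
\]
is injective on every fibre. The case $r=0$ is allowed. Given such forms, we set
\[
\rho=c-r,\qquad\cQ=\cC/\cD,\qquad I'=I/(f_1,\dots,f_r).
\]

\begin{lem}\label{sequence}
Let $f_1,\dots,f_r$ be transversal.
\begin{enumerate}[label=\textup{\roman*.}]
\item They form a regular sequence. If $r=c$, they generate $I$. If $r<c$, then $I'\neq0$ and $\pd I'\leq p-1$.
\item The roots can be numbered so that $x_{\rho+j}=a_j$ for all $j$. Then $c(\cQ^*)=\prod_{i\leq\rho}(1+x_ih)$ on every $Z$ as in Lemma \ref{roots}.
\end{enumerate}
\end{lem}

\begin{proof}
Near each point of $X$, the $f_j$ are part of a regular sequence generating $\cI_X$. Every component of their zero scheme has dimension at least $N-r$, so it meets $X$, because $n\geq c$. Hence it has codimension $r$. If $r=c$, this zero scheme agrees with $X$ near $X$ and has no other component, so it is $X$. Its ideal $(f_1,\dots,f_c)$ is saturated and therefore equals $I$. If $r<c$, the sequence
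\[
0\to I'\to S/(f_1,\dots,f_r)\to S/I\to0
\]
gives $I'\neq0$ and $\pd I'\leq\max(r,p-1)=p-1$.

For ii., take a resolution of a component of $X_{\mathrm{red}}$. There $h^c\neq0$, while $c_i(\cQ^*)=0$ for $\rho<i\leq c$. The Whitney formula then shows that $\prod_j(1+a_jT)$ divides $\prod_i(1+x_iT)$. The same formula gives the last assertion.
\end{proof}

From now on we fix transversal forms with $r<c$, and we number the roots as in the lemma, with
\[
x_\rho=\min(x_1,\dots,x_\rho).
\]
To deal with multiple roots we enlarge the ring of coefficients. Let $P(T)=\prod_{i\leq\rho}(T-x_i)$.

\begin{lem}\label{artin}
There are a finite local $\CC$-algebra $B$ and elements $z_1,\dots,z_\rho\in B$, with residues $x_1,\dots,x_\rho$, such that $\prod_i(T-z_i)=P(T)$ and $P'(z_\rho)\neq0$.
\end{lem}

\begin{proof}
Let $\mu$ be the multiplicity of $x_\rho$ as a root of $P$. Let $z_\rho$ be the class of $T$ in $B_0=\CC[T]/(T-x_\rho)^\mu$. Then $P(z_\rho)=0$ and $P'(z_\rho)\neq0$. The splitting algebra of $P(T)/(T-z_\rho)$ is finite and free over $B_0$. We take for $B$ its localization at the maximal ideal given by the ordering $x_1,\dots,x_{\rho-1}$. It is free over $B_0$, so it contains $B_0$.
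\end{proof}

\subsection{The flag bundle and a Koszul algebra}\label{flag}
Let $Z$ be a smooth irreducible projective variety, with a morphism to $X$ which is generically finite onto its image. Let $Y\to Z$ be the bundle of complete flags in $\cQ$. On $Y$ we have subbundles
\[
\cC=\cC^1\supset\cC^2\supset\dots\supset\cC^{c+1}=0,\qquad\cC^{\rho+1}=\cD,
\]
with line bundle quotients $L_i=\cC^i/\cC^{i+1}$ and $L_{\rho+j}=\cO(-a_j)$. Note that $L_\rho$ is a subbundle of $\cQ$. For $i\leq\rho$ we choose a Hermitian metric on $L_i$ and denote by $y_i$ the Chern form of $L_i^{-1}$.

Let $A^{\bullet,\bullet}$ be the algebra of smooth forms on $Y$. We adjoin anticommuting variables $\xi_1,\dots,\xi_\rho$ of degree one and consider the graded commutative algebra
\[
\cA=(A^{\bullet,\bullet}\otimes_\CC B)[\xi_1,\dots,\xi_\rho].
\]
Its differential is $\db$ on forms and sends $\xi_j$ to $y_j-z_j\omega$.

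By a \emph{Dolbeault complex} on $Y$ we mean a graded smooth bundle $M=\bigoplus_{i\geq0}M_i$, of finite rank in each degree, with a differential on $A^{0,\bullet}(M)$ satisfying the Leibniz rule with respect to $\db$. Here $A^{0,q}(M_i)$ has degree $q-i$. A complex $\dots\to M_1\to M_0$ of holomorphic bundles is an example. We define
\[
\Psi(M)=\Hh^*\bigl(\cA\otimes_{A^{0,\bullet}}A^{0,\bullet}(M)\bigr).
\]
This is a module over the $B$-algebra $\Psi(\cO)$, in which we still write $h$ for the class of $\omega$.

The part of the differential which preserves the degree of forms makes $M$ a complex of smooth bundles. A morphism which is a quasi-isomorphism on the fibres of these complexes induces an isomorphism on $\Psi$. Indeed, its cone is then split exact as a complex of smooth bundles, and one concludes with the finite filtration by antiholomorphic degree.

Let $e(M)\in\mathbb N\cup\{\infty\}$ be the least exponent $e$ such that $h^e\Psi(M)=0$. A short exact sequence of Dolbeault complexes gives a long exact sequence for $\Psi$. Therefore
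\begin{equation}\label{subadd}
\parbox{0.8\textwidth}{in a short exact sequence, the exponent of each term is at most the sum of the exponents of the other two.}
\end{equation}

By a \emph{monomial} we mean a line bundle written as $\cL=\cO(m)\otimes\bigotimes_iL_i^{k_i}$. We attach to this expression the number
\[
\lambda(\cL)=m-\sum_ik_ix_i .
\]

\begin{lem}\label{line}
If $\cL$ is a monomial and $\lambda(\cL)\neq0$, then $e(\cL)\leq1$.
\end{lem}

\begin{proof}
We may assume $k_i=0$ for $i>\rho$. Let $\nabla$ be the $(1,0)$-part of the Chern connection of $\cL$, extended $B$-linearly with $\nabla\xi_j=0$. The forms $y_j-z_j\omega$ are $\partial$-closed. Hence the graded commutator of $\nabla$ with the differential of $\cA\otimes\cL$ is $[\db,\nabla]$, the curvature of $\cL$. So the Chern form $m\omega-\sum k_iy_i$ acts as zero on $\Psi(\cL)$. In $\cA$ this form is cohomologous to $(m-\sum k_iz_i)\omega$. The coefficient has residue $\lambda(\cL)$, so it is a unit of $B$.
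\end{proof}

For the trivial bundle the situation is opposite.

\begin{lem}\label{varpi}
There is a class $\varpi\in\Psi(\cO)$ such that $b\,h^j\varpi\neq0$ for every non-zero $b\in B$ and every $j\leq\dim Z$.
\end{lem}

\begin{proof}
Let $\sigma_1,\dots,\sigma_\rho$ be the elementary symmetric polynomials in $\rho$ variables. By Lemmas \ref{sequence} and \ref{artin}, there are forms $\eta_i$ of type $(i,i-1)$ with $\db\eta_i=\sigma_i(y)-\sigma_i(z)\omega^i$. We can write
\[
\sigma_i(y)-\sigma_i(z)\omega^i=\sum_jb_{ij}\,(y_j-z_j\omega),\qquad
b_{ij}=\int_0^1(\partial_j\sigma_i)\bigl(sy+(1-s)z\omega\bigr)\,ds .
\]
Each $b_{ij}$ is a polynomial of degree $i-1$ in the closed forms $y_k,\omega$. Thus
\[
\prod_{i=1}^\rho\Bigl(\eta_i-\sum_jb_{ij}\xi_j\Bigr)
\]
is a product of cycles of $\cA$. Let $\varpi$ be its class.

Taking the coefficient of $\xi_1\cdots\xi_\rho$ sends boundaries of $\cA$ to $\db$-exact forms, and it sends the product above to $\pm\det(b_{ij})$. Modulo $\omega$ we have $b_{ij}=\frac1i(\partial_j\sigma_i)(y)$. Hence
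\[
\det(b_{ij})\equiv\pm\frac1{\rho!}\prod_{i<j}(y_i-y_j)\pmod\omega .
\]
Up to sign, $\prod_{i<j}(y_i-y_j)$ represents the Euler class of the fibres of $Y\to Z$, which has degree $\rho!$. It follows that
\[
\int_Y\omega^{\dim Z}\wedge\det(b_{ij})=\pm\int_Z\omega^{\dim Z}.
\]
This is a non-zero complex number, so $b\,h^{\dim Z}\varpi\neq0$.
\end{proof}

\section{The self-intersection of $X$}\label{self}

Let $F$ be the minimal graded free resolution of $I'$. By Lemma \ref{sequence} its terms are $F_0,\dots,F_{p-1}$. Let $F_Y$ be the pull-back to $Y$ of the associated complex of sheaves; its zeroth homology is $\cQ$. In this section we give a second description of $F_Y$. We place $\bigwedge^k\cC$ in homological degree $k$.

\begin{propo}\label{model}
There is an $A^{0,\bullet}$-linear derivation $\delta$ of the algebra $A^{0,\bullet}(\bigwedge\cC)$ with the following properties.
\begin{enumerate}[label=\textup{\roman*.}]
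\item It vanishes on $\cD$, it maps $\cC$ to $\bigoplus_{k\geq2}A^{0,k}(\bigwedge^k\cC)$, and $(\db+\delta)^2=0$.
\item The Dolbeault complex $M=\bigwedge\cC/\bigwedge\cD$, with differential $\db+\delta$, is connected to $F_Y[1]$ by fibrewise quasi-isomorphisms which commute with the projections to $\cQ[1]$.
\end{enumerate}
\end{propo}

Here $\bigwedge\cC/\bigwedge\cD$ is the quotient by the subalgebra $\bigwedge\cD$, not by the ideal generated by $\cD$.

\begin{proof}
Let $K=S[T_1,\dots,T_r]$ be the Koszul algebra of $f_1,\dots,f_r$. By adjoining homogeneous variables, finitely many in each homological degree, we extend it to a free graded commutative differential algebra $(\cT,d)$ resolving $S/I$ \cite{Tate}. As $K$ resolves $S/(f_1,\dots,f_r)$, the quotient complex $\cT/K$ is a free resolution of $I'$ shifted by one. It is therefore homotopy equivalent to $F[1]$, compatibly with the augmentations.

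Locally on $\pp^N$, the Koszul algebra of a regular sequence generating $\cI_X$ maps to $\cT$ by a morphism of algebras which is a homotopy equivalence. Hence the homology algebra of $\cT_Y$ is $\bigwedge\cC$. Since this is locally free, the cycles and boundaries of $\cT_Y$ are subbundles. Moreover $K_Y=\bigwedge\cD$, with zero differential.

Choose a smooth section $\varphi_0\colon\cC\to(\cT_Y)_1$ of the projection onto homology, equal to the natural inclusion on $\cD$. Its multiplicative extension, still denoted by $\varphi_0$, identifies $\bigwedge\cC$ with a complement of the boundaries in the cycles.

We construct by induction $\delta=\sum_{k\geq1}\delta_k$ and a morphism of $A^{0,\bullet}$-algebras
\[
\varphi\colon A^{0,\bullet}({\textstyle\bigwedge}\cC)\to A^{0,\bullet}(\cT_Y),\qquad\varphi|_{\cC}=\sum_{k\geq0}\varphi_k .
\]
Here $\delta_k$ maps $\cC$ to $A^{0,k}(\bigwedge^k\cC)$ and $\varphi_k$ maps $\cC$ to $A^{0,k}((\cT_Y)_{k+1})$. For $k\geq1$ both will vanish on $\cD$. Put $\fd=\db+\delta$ and
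\[
\epsilon=(\db+d)\varphi-\varphi\fd .
\]
Both $\epsilon$ and $\fd^2$ are $A^{0,\bullet}$-linear derivations, the first one along $\varphi$, and both vanish on $\cD$. They satisfy
\begin{equation}\label{defect}
(\db+d)\epsilon+\epsilon\fd=-\varphi\fd^2 .
\end{equation}

Suppose the terms of index less than $k$ have been chosen so that $\epsilon$ raises the degree of forms by at least $k$. For $k=1$ this holds because $d\varphi_0=0$. Let $\epsilon_k\colon\cC\to A^{0,k}((\cT_Y)_k)$ be the component of form degree $k$.

On $\cC$, the left-hand side of \eqref{defect} has no component of form degree less than $k$, and its component of degree $k$ is $d\epsilon_k$. The map $\varphi_0$ is injective and its image contains no non-zero boundary. Looking at the lowest component of $\fd^2$, we deduce that $\fd^2$ has no component of form degree at most $k$. Hence $d\epsilon_k=0$.

We can therefore write $\epsilon_k=\varphi_0\delta_k-d\varphi_k$. Using smooth splittings, we choose $\delta_k$ and $\varphi_k$ to depend linearly on $\epsilon_k$, so that they vanish on $\cD$. Adding them to $\delta$ and $\varphi$ removes $\epsilon_k$. For $k=1$ we have $\epsilon_1=\db\varphi_0-\varphi_0\db$. Its image in $\cC$ is zero, because the projection $(\cT_Y)_1\to\cC$ is holomorphic. Thus $\delta_1=0$.

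After $\dim Y$ steps we get $\epsilon=0$, and then $\fd^2=0$ by \eqref{defect}. The morphism $\varphi$ is a fibrewise quasi-isomorphism and is the identity on $\bigwedge\cD$. So it induces a fibrewise quasi-isomorphism $M\to(\cT/K)_Y$. Its only component with values in $(\cT/K)_1$ is $\varphi_0$ on $\cC$, so it commutes with the projections to $\cQ[1]$.
\end{proof}

Let $M'\subset M$ be the part of exterior degree at least two. We have an exact sequence of Dolbeault complexes
\begin{equation}\label{ses}
0\to M'\to M\to\cQ[1]\to0 .
\end{equation}

For $\Sigma\subset\{1,\dots,c\}$ we put
\[
L_\Sigma=\bigotimes_{i\in\Sigma}L_i,\qquad x_\Sigma=\sum_{i\in\Sigma}x_i,\qquad w(\Sigma)=\sum_{i\in\Sigma}(c-2+i).
\]
We call $\Sigma$ \emph{admissible} if it contains an index $i\leq\rho$. There are exponentially many such sets, but the next lemma arranges them in few levels.

\begin{lem}\label{filtration}
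The complex $M$ has a decreasing filtration by Dolbeault subcomplexes whose $w$-th quotient is the direct sum of the holomorphic line bundles $L_\Sigma[\,|\Sigma|\,]$, for $\Sigma$ admissible with $w(\Sigma)=w$. It has at most $J+c$ non-zero quotients. The subcomplex $M'$ is a term of the filtration, and at most $J$ of the non-zero quotients belong to it.
\end{lem}

\begin{proof}
Give $\cC^i$ the weight $c-2+i$, and take the induced multiplicative filtration of $\bigwedge\cC$. Its terms are holomorphic subbundles, and the associated graded bundle is $\bigwedge(\bigoplus_iL_i)$.

A single factor has weight at most $2c-2$, while a product of two or more factors has weight at least $2c-1$. So $\delta$ strictly raises the weight on $\cC$. Being a derivation, it strictly raises the weight everywhere. Thus $\db+\delta$ preserves the filtration and induces $\db$ on the quotients. Dividing by $\bigwedge\cD$ removes the sets which are not admissible.

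The largest weight is $3\binom c2=t-2$. The weights of $M$ lie in $[c-1,t-2]$, and $M'$ is the part with weights in $[2c-1,t-2]$. These intervals contain $J+c$ and $J$ integers.
\end{proof}

\begin{coro}\label{estimates}
Let $\cL$ be a monomial.
\begin{enumerate}[label=\textup{\roman*.}]
\item If $\lambda(\cL)$ is not the degree of a basis element of $F$, then $e(M\otimes\cL)\leq p$.
\item If $\lambda(\cL)\neq x_\Sigma$ for every admissible $\Sigma$ with $|\Sigma|\geq2$, then $e(M'\otimes\cL)\leq J$.
\end{enumerate}
\end{coro}

\begin{proof}
By Proposition \ref{model}, $e(M\otimes\cL)=e(F_Y\otimes\cL)$. The complex $F_Y\otimes\cL$ has at most $p$ terms, each of them a direct sum of monomials with $\lambda\neq0$. So i.\ follows from Lemma \ref{line} and \eqref{subadd}. Part ii.\ follows in the same way from Lemma \ref{filtration}.
\end{proof}

\section{An upper bound for the degree of the next equation}\label{bound}

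In this section $Z$ is a resolution of an irreducible component of $X_{\mathrm{red}}$, so $\dim Z=n$. The normal bundle of a non-reduced scheme need not be ample, and we must first show that its Chern roots are positive.

\begin{propo}\label{positive}
We have $x_i>0$ for all $i$.
\end{propo}

\begin{proof}
Apply the previous constructions with $r=0$. Suppose that $\Sigma_0=\{i: x_i<0\}$ is not empty, and let $\cL=L_{\Sigma_0}^{-1}$. Then $\lambda(\cL)=x_{\Sigma_0}<0$, so $e(M\otimes\cL)\leq p$ by Corollary \ref{estimates}.

No root is zero. Hence $x_\Sigma>x_{\Sigma_0}$, and $\lambda(L_\Sigma\otimes\cL)\neq0$, for every $\Sigma\neq\Sigma_0$. Let $G$ be the quotient of weight $w(\Sigma_0)$ in the filtration of $M\otimes\cL$. There are at most $J+c-1$ other quotients, and each has exponent at most one by Lemma \ref{line}. From \eqref{subadd} and \eqref{budget} we get
\[
e(G)\leq p+J+c-1\leq n .
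\]
But a shift of $\cO$ is a direct summand of $G$, and $h^n\varpi\neq0$ by Lemma \ref{varpi}. This is a contradiction.
\end{proof}

We return to an arbitrary $r<c$. By Proposition \ref{positive} and the choice of $x_\rho$,
\begin{equation}\label{gap}
x_\Sigma>x_\rho\qquad\text{for every admissible $\Sigma$ with $|\Sigma|\geq2$.}
\end{equation}
Let $a$ be the least degree of a non-zero element of $I'$.

\begin{propo}\label{degree}
We have $a\leq x_\rho$.
\end{propo}

\begin{proof}
Suppose $a>x_\rho$ and take $\cL=L_\rho^{-1}$, so that $\lambda(\cL)=x_\rho$. Every basis element of $F$ has degree at least $a$. By this and \eqref{gap}, both parts of Corollary \ref{estimates} apply. From \eqref{ses} we obtain
\begin{equation}\label{eQ}
e(\cQ\otimes L_\rho^{-1})\leq p+J .
\end{equation}

Choose a smooth splitting $\cQ\cong\bigoplus_{i\leq\rho}L_i$ of the flag. Let $\nabla$ be the direct sum of the $(1,0)$-parts of the Chern connections. Then $\Theta=\frac{\sqrt{-1}}{2\pi}[\db,\nabla]$ is a $\db$-closed $(1,1)$-form with values in the endomorphisms of $\cQ$ preserving the flag, and it acts on $L_i$ as $-y_i$. Consequently
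\[
u=\prod_{i<\rho}(\Theta+y_i)
\]
is a $\db$-closed form with values in $\mathcal{H}om(\cQ,L_\rho)$. Its restriction to $L_\rho$ is $\prod_{i<\rho}(y_i-y_\rho)$, which is cohomologous in $\cA$ to $\pm P'(z_\rho)\,\omega^{\rho-1}$.

The inclusion $L_\rho\subset\cQ$ and the form $u$ thus give maps
\[
\Psi(\cO)\to\Psi(\cQ\otimes L_\rho^{-1})\to\Psi(\cO)
\]
which commute with $h$ and whose composition is multiplication by $\pm P'(z_\rho)h^{\rho-1}$. By \eqref{eQ},
\[
P'(z_\rho)\,h^{p+J+\rho-1}\,\varpi=0 .
\]
The exponent is at most $n$ by \eqref{budget}, and $P'(z_\rho)\neq0$. This contradicts Lemma \ref{varpi}.
\end{proof}

\section{Transversality and the complete intersection property}\label{trans}

Let $f\in I$ be a form of degree $a$ whose class in $I'$ is not zero. It corresponds to a basis element of $F_0$, hence to a morphism of complexes $S\to F(a)$. We first show that a power of $h$ factors through this morphism. The variety $Z$ is again arbitrary, as in Sect.~\ref{flag}.

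\begin{lem}\label{factor}
There is a map $\Psi(F_Y(a))\to\Psi(\cO)$, commuting with $h$, whose composition with $f\colon\Psi(\cO)\to\Psi(F_Y(a))$ is multiplication by a non-zero scalar multiple of $h^{p-1}$.
\end{lem}

\begin{proof}
Put $s=p-1\leq N$, and let $E$ be the Koszul resolution of the residue field of $S$. As $a$ is the least degree in $I'$, there is a graded homomorphism $I'(a)\to\CC$ sending $f$ to $1$. Lift it to a morphism $F(a)\to E$. Its image lies in the subcomplex $E_{\leq s}=(E_s\to\dots\to E_0)$, and the composition $S\to F(a)\to E_{\leq s}$ is the inclusion of $E_0$.

On $\pp^N$, the only homology sheaf of $E_{\leq s}$ is $\Omega^s_{\pp^N}$, in degree $s$. The inclusion of $E_0$ thus defines an element of $\Hh^s(\Omega^s_{\pp^N})$. This is the image of $1$ under the connecting maps $\Hh^i(\Omega^i_{\pp^N})\to\Hh^{i+1}(\Omega^{i+1}_{\pp^N})$, which are isomorphisms for $i<N$. So it is a non-zero multiple of $h^s$. The required map is
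\[
\Psi(F_Y(a))\to\Psi((E_{\leq s})_Y)\cong\Psi(\Omega^s_{\pp^N}[s])\to\Psi(\cO),
\]
where the last arrow is given by pulling back forms to $Y$ and taking the wedge product.
\end{proof}

\begin{propo}\label{step}
The forms $f_1,\dots,f_r,f$ are transversal.
\end{propo}

\begin{proof}
We must show that the section $\bar f$ of $\cQ(a)$ defined by $f$ has no zero on $X$. Otherwise, let $Z$ be a resolution of an irreducible component of its zero set. Then $\dim Z\geq n-\rho\geq n-c$.

By Proposition \ref{model} we may identify $\Psi(F_Y(a))$ with $\Psi(M(a))$, up to a shift. The image of $f\varpi$ in $\Psi(\cQ(a))$ is $\bar f\varpi$, which is zero because $\bar f$ vanishes on $Y$. By \eqref{ses}, the class $f\varpi$ comes from $\Psi(M'(a))$.

By Proposition \ref{degree} and \eqref{gap}, we have $a\leq x_\rho<x_\Sigma$ for every admissible $\Sigma$ with $|\Sigma|\geq2$. Corollary \ref{estimates} gives $e(M'(a))\leq J$, so $h^Jf\varpi=0$. By Lemma \ref{factor},
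\[
h^{p-1+J}\varpi=0 .
\]
However, $p-1+J\leq n-c\leq\dim Z$ by \eqref{budget}. This contradicts Lemma \ref{varpi}.
\end{proof}

\begin{thm}\label{main}
Let $X\subset\pp^N$ be a local complete intersection of pure codimension $c\geq2$, with saturated ideal $I$. If $\depth S/I\geq3\binom c2+2$, then $I$ is generated by $c$ forms.
\end{thm}

\begin{proof}
Starting from $r=0$ and applying Proposition \ref{step} $c$ times, we obtain $c$ transversal forms. They generate $I$ by Lemma \ref{sequence}.
\end{proof}

\begin{rmk}
The Segre variety $\pp^1\times\pp^c\subset\pp^{2c+1}$ is smooth of codimension $c$, and its coordinate ring has depth $c+2$. So the best possible bound in Theorem \ref{main} is at least $c+3$. For $c=2$ this equals the bound we obtain.
\end{rmk}

\section{Arbitrary ideals and Hilbert schemes}\label{appl}

We keep the notation $t=3\binom c2+2$. For an ideal $I\subset S$, the primes at which $I$ needs more than $c$ generators are those containing the Fitting ideal $\operatorname{Fitt}_c(I)$.

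\begin{thm}\label{height}
Let $I\subset S$ be an ideal of height $c\geq2$, homogeneous for some positive degrees of the variables. If $I$ is not a complete intersection, then
\[
\operatorname{ht}\operatorname{Fitt}_c(I)\leq\pd(S/I)+3\tbinom c2+1 .
\]
\end{thm}

\begin{proof}
Replacing each variable of degree $w$ by the $w$-th power of a variable of degree one is a finite flat extension. It preserves heights and Betti numbers, and it commutes with Fitting ideals. So we may assume that the grading is standard.

Let $G$ be the minimal resolution of $S/I$, of length $p$, and let $X\subset\pp^N$ be the scheme defined by $I$. Suppose that $\ell=\operatorname{ht}\operatorname{Fitt}_c(I)\geq p+t$. Away from the zero set of $\operatorname{Fitt}_c(I)$, the scheme $X$ is a local complete intersection of pure codimension $c$. A general linear subspace $\Pi\cong\pp^{\ell-1}$ avoids this zero set and meets $X$ properly. Hence the equations of $\Pi$ form a regular sequence on $\cO_X$ at each point of $X\cap\Pi$, and $X\cap\Pi$ is a local complete intersection of pure codimension $c$ in $\Pi$.

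Let $\bar S$ be the coordinate ring of $\Pi$. The complex $G\otimes\bar S$ has length $p<\ell$, and its higher homology has finite length. By the acyclicity lemma \cite{PS} it is a resolution of $\bar S/I\bar S$, clearly minimal. Thus
\[
\depth\bar S/I\bar S=\ell-p\geq t,
\]
and in particular $I\bar S$ is saturated. By Theorem \ref{main}, $G_1$ has rank $c$. So $I$ is a complete intersection, contrary to the hypothesis.
\end{proof}

Finally, subschemes of large depth cannot be deformed to local complete intersections, except in the obvious case.

\begin{coro}\label{hilb}
Let $X_0\subset\pp^N$ be any closed subscheme of codimension $c\geq2$ such that $\Hh^i_*(\cI_{X_0})=0$ for $1\leq i\leq3\binom c2+1$. Let $\mathcal H$ be an irreducible component of the Hilbert scheme containing $X_0$. Then either the general point of $\mathcal H$ is a complete intersection, or no point of $\mathcal H$ is a local complete intersection.
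\end{coro}

\begin{proof}
Fix $m\geq0$. For $X$ near $X_0$, semicontinuity and the vanishing of $\Hh^1_*(\cI_{X_0})$ give
\[
\dim(S/I_{X_0})_m\leq\dim(S/I_X)_m\leq h^0(\cO_X(m))\leq h^0(\cO_{X_0}(m))=\dim(S/I_{X_0})_m .
\]
Regularity is bounded on $\mathcal H$, so only finitely many $m$ matter, and the Hilbert function is constant near $X_0$. There the coordinate rings form a flat family and their Betti numbers are upper semicontinuous. So they have depth at least $t$ on a dense open subset of $\mathcal H$.

Being a local complete intersection is also an open condition. If some point of $\mathcal H$ satisfies it, the general point satisfies both conditions. It is then connected, hence of pure codimension $c$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
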